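# Partial regularity for nondifferentiable elliptic equations: a dimension bound, finite Isaacs equations, and a nowhere $C^2$ solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gutiérrez and Huang proved that solutions of uniformly elliptic equations with Hölder data and convex or concave tangent operators are $C^{2,\alpha}$ off a closed null set. Under a weaker hypothesis, we show that this set has Hausdorff dimension at most $n-c\alpha$. We then prove $C^{2,\alpha}$ regularity on an open dense set for every Isaacs equation with finitely many controls and Hölder coefficients. In dimensions $n\ge5$ this is sharp in two ways. With finitely many controls the singular set can have positive measure, and with infinitely many it can be the whole domain.

## 1. Introduction

Let $\mathcal S$ be the space of symmetric $n\times n$ matrices with the operator norm. Let $\mathcal P^+(M)$ and $\mathcal P^-(M)$ be the supremum and infimum of $\operatorname{tr}(AM)$ over $\lambda I\le A\le\Lambda I$. For $0<\alpha<1$, call $F:\mathcal S\times\Omega\to\mathbb R$ an *$\alpha$-operator* if

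$$\mathcal P^-(M-N)\le F(M,x)-F(N,x)\le\mathcal P^+(M-N),\tag{1}$$

$$|F(M,x)-F(M,y)|\le A_0(1+\|M\|)|x-y|^\alpha .\tag{2}$$

We study continuous viscosity solutions of $F(D^2u,x)=0$. A $C^\alpha$ right-hand side can be absorbed into $F$. The main examples are the uniformly elliptic Isaacs equations

$$\inf_\gamma\sup_\beta\,\big[\operatorname{tr}(A_{\beta\gamma}(x)D^2u)-f_{\beta\gamma}(x)\big]=0,\tag{3}$$

which we call *finite* if both index sets are finite.

Let $\operatorname{Sing}(u)$ be the complement in $\Omega$ of the largest open set on which $u$ is $C^2$. Let $\mathcal N(u)\subset\operatorname{Sing}(u)$ be the set of points where $u$ has no second-order Taylor expansion.

### Previous results

- Armstrong, Silvestre and Smart [ASS], using Savin's flatness theorem [S], proved $\dim_H\operatorname{Sing}(u)\le n-\varepsilon$ for $F(D^2u)=0$ with $DF$ uniformly continuous. They asked what happens for (3) with constant matrices and $f_{\beta\gamma}=0$.

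- Gutiérrez and Huang [GH, Theorem 1.1] treat $\alpha$-operators with $\alpha<\alpha_0$, the Evans–Krylov exponent. Their hypothesis (H1) says that $F(\cdot,x)$ agrees to first order at each $M_0$ with a convex or concave elliptic operator, uniformly in $x$ and for bounded $M_0$. They conclude that $u\in C^{2,\alpha}$ off a closed set of measure zero. They bound the dimension only for $F(D^2u)=f\in C\cap W^{1,n}$, and only for the $W^{2,\mathrm{VMO}}$ singular set. They cover finite Isaacs equations whose switching hyperplanes are parallel.

- Sobral and Teixeira [ST] obtain a dimension bound for $F(D^2u)=0$ when all solutions of all tangent equations are twice differentiable.

- Cabré and Caffarelli [CaC] proved full $C^{2,\alpha}$ regularity for $\min\{L_1u,\max\{L_2u,L_3u\}\}=0$. Nadirashvili, Tkachev and Vlăduţ [NTV] found a non-$C^2$ solution of a uniformly elliptic equation in $\mathbb R^5$.

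- Chu [Chu] proved $\dim_H\mathcal N(u)\le n-\varepsilon$ for every uniformly elliptic equation $F(D^2u)=0$. He also showed that any compact *nowhere dense* subset of $\mathbb R^5$ is a singular set, up to a countable set. His solutions are smooth on an open dense set.

### New results

A *blow-up* of $F$ at $(M_0,x_0)$ is a locally uniform limit

$$T(N)=\lim_{j\to\infty}\frac{F(M_j+t_jN,x_j)-F(M_j,x_j)}{t_j},\qquad (M_j,x_j)\to(M_0,x_0),\quad t_j\to0^+ .$$

An $\alpha$-operator is *tame at* $(M_0,x_0)$ if, for each such $T$, every solution of $T(D^2v)=0$ in $B_1$ equals a quadratic polynomial plus $o(|y|^{2+\alpha})$ as $y\to0$. No uniformity is required. We call $F$ *tame* if it is tame at every point of $\{F=0\}$. This is a local, $x$-dependent variant of the condition in [ST].

Under (H1) every blow-up is a limit of convex or of concave functions. So (H1) implies tameness for $\alpha<\alpha_0$, by Evans–Krylov. The converse fails. The operator of [CaC] is tame for small $\alpha$, but it violates (H1) at $0$ when the $L_i$ are linearly independent linear forms.

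**Theorem 1.** *Let $F$ be an $\alpha$-operator and let $F(D^2u,x)=0$ in $\Omega$. There is $c=c(n,\lambda,\Lambda)>0$ such that:*

*(a) $\dim_H\mathcal N(u)\le n-c\alpha$.*

*(b) If $F$ is tame, then $\operatorname{Sing}(u)=\mathcal N(u)$ and $u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\operatorname{Sing}(u))$.*

In particular, under the hypotheses of [GH, Theorem 1.1], the singular set has dimension at most $n-c\alpha$. Part (a) extends Chu's bound to Hölder dependence on $x$, where the equation cannot be differentiated.

**Theorem 2.** *Let $F$ be an $\alpha$-operator. Suppose that $\{F=0\}\subset\bigcup_i\{G_i=0\}$ for countably many tame $\alpha$-operators $G_i$, whose constants may depend on $i$. Then every solution of $F(D^2u,x)=0$ is locally $C^{2,\alpha}$ on an open dense set. For every $\alpha\in(0,1)$, this applies to:*

*(i) all finite Isaacs equations with $C^\alpha$ coefficients;*

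*(ii) all equations $F(D^2u)=f(x)$ with $F$ uniformly elliptic and semialgebraic, and $f\in C^\alpha$.*

The next theorem shows that "dense" cannot be improved to "full measure" in (i). To my knowledge, it also gives the first nonclassical solution of a finite Isaacs equation.

**Theorem 3.** *Let $n=5$ and $0<\alpha<1$.*

*(a) Some finite Isaacs equation with constant coefficients has a solution in $C^{1,1}_{\rm loc}(\mathbb R^5)\cap C^{2,\alpha}_{\rm loc}(\mathbb R^5\setminus\{0\})$ that is homogeneous of degree two and is not $C^2$.*

*(b) For every compact nowhere dense $K\subset\mathbb R^5$, some finite Isaacs equation with constant $A_{\beta\gamma}$ and with $f_{\beta\gamma}\in C^\alpha$ has a solution with $\operatorname{Sing}(u)\supset K$.*

Without a structural hypothesis there need not be any regular point.

**Theorem 4.** *For every closed set $K\subset\mathbb R^5$ there are an operator $F=F(M)$ satisfying (1), with absolute constants, and a solution $u\in C^{1,1}_{\rm loc}(\mathbb R^5)$ of $F(D^2u)=0$ with $\operatorname{Sing}(u)=K$. Moreover, $D^2u$ is not VMO near any point of $K$. In particular, there is a solution that is not $C^2$ on any nonempty open set.*

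The examples extend to $n>5$ by adding dummy variables. For $n\ge6$, Theorem 3(a) and the nowhere $C^2$ example on a ball also hold with $f_{\beta\gamma}=0$, which is the class asked about in [ASS]. See Section 8.

## 2. Standard tools

Write $v\in S(b)$ if $\mathcal P^-(D^2v)\le b$ and $\mathcal P^+(D^2v)\ge-b$ in the viscosity sense. A solution of $F=0$ lies in $S(\sup|F(0,\cdot)|)$. Constants depending only on $n,\lambda,\Lambda$ are called universal. The letter $q$ always denotes a polynomial of degree at most two.

**(T1)** Functions in $S(b)$ satisfy interior Hölder estimates. In a ball with Hölder boundary values they satisfy global ones [CC, Propositions 4.10, 4.13].

**(T2)** Let $v\in S(b)$ near a closed ball $\overline B$, and suppose $\max_{\overline B}(v-q)>\max_{\partial B}(v-q)$. Then $v-q$ is touched from above by affine functions on a subset of $B$ of positive measure. This follows from the ABP estimate [CC, Theorem 3.2].

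**(T3)** There are universal $C,\varepsilon>0$ with the following properties. Let $|v|\le b$ in $B_1$ and $t>0$.

- If $v\in S(b)$, then for all $z\in B_{1/2}$ outside a set of measure $C(b/t)^\varepsilon$ there is an affine $\ell$ with $|v-\ell|\le t|\cdot-z|^2$ in $B_1$.
- If $T(D^2v)=0$ with $T=T(M)$ satisfying (1), then for all $z\in B_{1/2}$ outside a set of measure $C(b/t)^\varepsilon$ there is $q$ with $|v-q|\le t|\cdot-z|^3$ in $B_1$.

These are [ASS, Proposition 3.1 and Lemma 5.2], whose proofs use only (1). See also [GH, Theorem 4.4].

**(T4)** A $C^{1,1}_{\rm loc}$ function that solves a continuous elliptic equation almost everywhere is a viscosity solution [L].

**(T5)** Put $e(x,r)=\inf_q\|u-q\|_{L^\infty(B_r(x))}$. If $e(x,2^{-k})=O(2^{-k(2+a)})$ for some $a>0$, then $x\notin\mathcal N(u)$. If $e(x,r)\le Cr^{2+\alpha}$ for all $x$ in a ball and all $r\le r_0$, then $u$ is locally $C^{2,\alpha}$ in that ball. This is Campanato's criterion.

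## 3. Proof of Theorem 1(a)

We freeze the coefficients at an intermediate scale, with an algebraic error.

**Lemma 5.** *Let $G$ be continuous and satisfy (1) on $\mathcal S\times B_2$, and put $G_0=G(\cdot,0)$. Assume $|G_0(0)|\le1$ and*

$$|G(M,x)-G_0(M)|\le\eta(1+\|M\|),\qquad 0<\eta\le1.$$

*Let $G(D^2u,x)=0$ and $|u|\le1$ in $B_2$. Let $v$ solve $G_0(D^2v)=0$ in $B_1$ with $v=u$ on $\partial B_1$. Then $|u-v|\le C\eta^\nu$ in $B_1$, with universal $C$ and $\nu\in(0,1)$.*

*Proof.* The function $v$ exists by Perron's method. By (T1), $u$ and $v$ are universally bounded in $C^\sigma(\overline B_1)$ for a universal $\sigma\in(0,1)$. Put $\theta=\sqrt\eta$ and $b=5\theta/(n\lambda)$. Maximize

$$\Phi(x,y)=u(x)-v(y)-\frac{|x-y|^2}{2\theta}+\frac b2|y|^2$$

over $\overline B_1\times\overline B_1$.

At an interior maximum, the theorem on sums [CIL, Theorem 3.2] gives $X\le Y$ with $\|X\|\le3/\theta$ and

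$$G(X,x)\ge0\ge G_0(Y+bI)\ge G_0(X)+5\theta .$$

Then $5\theta\le\eta(1+3/\theta)\le4\theta$, which is impossible.

So at a maximum one of $x,y$ lies on $\partial B_1$, where $u=v$. Hence

$$\sup_{B_1}(u-v)\le\max\Phi\le\sup_{s\ge0}\Big(Cs^\sigma-\frac{s^2}{2\theta}\Big)+b\le C\eta^{\sigma/4}.$$

Apply the same argument to $-u$ and $-v$. ∎

Theorem 1(a) is local. We may therefore assume $\overline B_1\subset\Omega$ and estimate $\mathcal N(u)\cap B_{1/4}$. From now on $C$ may depend on $u$ and $F$. For small $\rho>0$ set

$$a=\alpha\nu/12,\qquad t=\rho^{-a},\qquad r=\rho^{1+4a}.$$

Let $E$ be the set of $z\in B_{1/2}$ for which some affine $\ell_z$ satisfies $|u-\ell_z|\le t|\cdot-z|^2$ in $B_1$. By (T3), $|B_{1/2}\setminus E|\le Ct^{-\varepsilon}$.

Cover $E$ by at most $C\rho^{-n}$ balls $B_{\rho/2}(z)$ with $z\in E$. For each centre $z$, the function

$$u_z(y)=\frac{(u-\ell_z)(z+\rho y)}{4t\rho^2}$$

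satisfies the hypotheses of Lemma 5, with $G(M,y)=F(4tM,z+\rho y)/(4t)$ and $\eta=C\rho^\alpha$. So $|u_z-v_z|\le C\rho^{12a}$ in $B_1$, where $v_z$ solves an equation independent of $y$ and $|v_z|\le2$.

Apply the second part of (T3) to $v_z$. For all $y\in B_{1/2}$ outside a set of measure $Ct^{-\varepsilon}$, some $q$ satisfies

$$|u_z-q|\le C\rho^{12a}+t(2r/\rho)^3\le Ct\rho^{12a}\quad\text{in }B_{2r/\rho}(y).$$

Since $\rho^2=o(r)$, at $x=z+\rho y$ this gives

$$e(x,2r)\le Ct^2\rho^{2+12a}=Cr^2\rho^{2a}\le r^{2+a}.$$

Adding up the exceptional sets, we obtain for all small $r$

$$\big|\{x\in B_{1/2}:e(x,2r)>r^{2+a}\}\big|\le Ct^{-\varepsilon}\le Cr^{a\varepsilon/2}.\tag{4}$$

Let $Z_r=\{x\in B_{1/4}:e(x,r)>r^{2+a}\}$. Its $r$-neighbourhood lies in the set in (4). Hence $Z_r$ is covered by $Cr^{-n+a\varepsilon/2}$ balls of radius $2r$. It follows that $\limsup_kZ_{2^{-k}}$ has zero $\mathcal H^s$ measure for every $s>n-a\varepsilon/2$. By (T5), this set contains $\mathcal N(u)\cap B_{1/4}$. This proves (a) with $c=\nu\varepsilon/24$. ∎

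The last covering step is the one used in [Chu].

## 4. Proofs of Theorems 1(b) and 2

For $x\notin\mathcal N(u)$, let $D^2u(x)$ be the Hessian of the Taylor polynomial. Put

$$\Gamma=\{(D^2u(x),x):x\in\Omega\setminus\mathcal N(u)\}.$$

Testing with the Taylor polynomial plus or minus $\delta|\cdot-x|^2$ shows that $F=0$ on $\Gamma$.

The following flatness result involves two operators. The operator $F$ supplies compactness. The operator $G$, which need only vanish on a small piece of $\Gamma$, supplies the limit equation.

**Proposition 6.** *Let $F,G$ be $\alpha$-operators, let $F(D^2u,x)=0$, and let $(M_0,x_0)\in\Gamma$. Suppose that $G$ is tame at $(M_0,x_0)$ and vanishes on $\Gamma\cap W$ for some neighbourhood $W$ of that point. Then $u$ is $C^{2,\alpha}$ near $x_0$.*

*Proof.* As in [ST], we let the radius of improvement vary.

**Claim.** There is $\delta\in(0,\frac12)$ with the following property. Suppose

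$$|x-x_0|\le\delta,\quad\|D^2q-M_0\|\le\delta,\quad0<t\le\delta,\quad r^\alpha\le\delta t,\quad\|u-q\|_{L^\infty(B_r(x))}\le tr^2 .$$

Then there are $\mu\in[\delta,\frac12]$ and $q'$ with $\|u-q'\|_{L^\infty(B_{\mu r}(x))}\le\mu^\alpha t(\mu r)^2$.

Suppose the claim fails for $\delta=1/j$, with data $x_j,q_j,t_j,r_j$. Put $M_j=D^2q_j$ and

$$v_j(y)=\frac{(u-q_j)(x_j+r_jy)}{t_jr_j^2},\qquad F_j(N,y)=\frac{F(M_j+t_jN,x_j+r_jy)}{t_j},\qquad G_j(N)=\frac{G(M_j+t_jN,x_j)}{t_j}.$$

*Compactness.* We have $|v_j|\le1$ and $F_j(D^2v_j,y)=0$ in $B_1$. The oscillation of $F_j(0,\cdot)$ is $O(r_j^\alpha/t_j)$, which tends to $0$. Touching $v_j$ from above and below by vertical translates of $\pm16|y|^2$ therefore gives $|F_j(0,\cdot)|\le C$. Thus $v_j\in S(C)$. By (T1), a subsequence converges locally uniformly to some $v$.

*The limit equation.* Let $\varphi$ be a quadratic polynomial such that $v-\varphi$ has a strict local maximum. By Theorem 1(a), $v_j$ has a second-order expansion almost everywhere. So for large $j$, (T2) gives a point $y_j$ with such an expansion and with

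$$N_j:=D^2v_j(y_j)\le D^2\varphi .$$

Since also $\mathcal P^+(N_j)\ge-C$, the $N_j$ are bounded. Hence $(M_j+t_jN_j,\,x_j+r_jy_j)\in\Gamma\cap W$ for large $j$, and $G$ vanishes at this point. By (2),

$$G_j(N_j)=O(r_j^\alpha/t_j)\to0.$$

At least one such $\varphi$ exists, so the equi-Lipschitz functions $G_j$ are locally bounded. Pass to a subsequence with $G_j\to G_\infty$ locally uniformly. For every such $\varphi$, monotonicity now gives $G_\infty(D^2\varphi)\ge0$. Minima are treated symmetrically. Hence $G_\infty(D^2v)=0$ in the viscosity sense.

Choose $s$ with $G_\infty(sI)=0$. Then $T=G_\infty(sI+\cdot)$ is a blow-up of $G$ at $(M_0,x_0)$, with base points $(M_j+t_jsI,x_j)$. The function $v-s|y|^2/2$ solves $T=0$. By tameness there are $q$ and $\mu\in(0,\frac12]$ with $|v-q|\le\frac12\mu^{2+\alpha}$ in $B_\mu$.

For large $j$ we then have $\mu\ge1/j$ and $|v_j-q|\le\mu^{2+\alpha}$ in $B_\mu$. Scaling back gives a contradiction, and the claim follows.

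*Iteration.* The step $(r,t)\mapsto(\mu r,\mu^\alpha t)$ preserves $r^\alpha/t$. It changes $D^2q$ by at most $C_n\delta^{-2}t$.

Choose $t_0\le\delta$ with $C_n\delta^{-2}t_0/(1-2^{-\alpha})\le\delta$. Let $q_0$ be the Taylor polynomial at $x_0$. Choose $r_0$ with $r_0^\alpha\le\delta t_0$ and $|u-q_0|\le t_0r_0^2$ in $B_{2r_0}(x_0)$.

Starting from $(q_0,r_0,t_0)$, the claim can be iterated indefinitely at every $x\in B_{r_0}(x_0)$. Consecutive radii have ratio at least $\delta$. So $e(x,r)\le Cr^{2+\alpha}$ for all such $x$ and all $r\le r_0$. Now apply (T5). ∎

Taking $G=F$ proves **Theorem 1(b)**.

**Proof of Theorem 2.** Let $B\subset\Omega$ be any open ball. Let $X$ be the closure of $\Gamma\cap(\mathcal S\times B)$ in $\mathcal S\times B$. It is nonempty and locally compact, and $F=0$ on $X$. So $X$ is covered by the closed sets $\{G_i=0\}$.

By Baire's theorem there are an index $i$ and an open set $W\subset\mathcal S\times B$ with

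$$\emptyset\ne X\cap W\subset\{G_i=0\}.$$

The set $W$ contains a point of $\Gamma$. By Proposition 6, $u$ is $C^{2,\alpha}$ near a point of $B$. This proves the main assertion.

For (i), take the operators $\operatorname{tr}(A_{\beta\gamma}(x)M)-f_{\beta\gamma}(x)$. Their blow-ups are linear with constant coefficients, so they are tame.

For (ii), $\mathcal S$ is a finite union of $C^1$ submanifolds on each of which $F$ is $C^1$ [vdD, Chapter 7]. Let $M_0$ lie on one of them, $Y$. The differential of $F|_Y$ at $M_0$ is bounded above by the sublinear function $\mathcal P^+$. By Hahn–Banach it extends to a functional $\operatorname{tr}(A\,\cdot)\le\mathcal P^+$, and then $\lambda I\le A\le\Lambda I$.

Let $\pi$ be a local $C^1$ retraction onto $Y$. The function $F(\pi M)+\operatorname{tr}A(M-\pi M)$ is $C^1$ near $M_0$, equals $F$ on $Y$, and has gradient $A$ at $M_0$. Cutting off its non-affine part at a small scale gives a uniformly elliptic $g\in C^1(\mathcal S)$ that equals $F$ on $Y$ near $M_0$.

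The operator $g(M)-f(x)$ has linear blow-ups, so it is tame. Countably many such neighbourhoods cover each $Y$. ∎

## 5. The Cartan cubic

Identify $\mathbb R^5$ with the traceless symmetric $3\times3$ matrices, with the Frobenius norm. Put

$$P(x)=\sqrt6\operatorname{tr}x^3,\qquad w=P/|x|,\qquad U=P+w.$$

Here $w$ is the solution of [NTV]. The Cartan cubic $P$ satisfies $\Delta P=0$, $|\nabla P|^2=9|x|^4$ and $|P|\le|x|^3$. The extreme eigenvalues of $D^2P(x)$ are $\pm6|x|$. At a unit vector $\theta$,

$$D^2w=D^2P-\nabla P\otimes\theta-\theta\otimes\nabla P+P\,(3\theta\otimes\theta-I).\tag{5}$$

Set $h(M)=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}$.

**Lemma 7.** *There is $\kappa\in(0,1)$ such that, for all $x,y\ne0$ and $M=D^2U(x)-D^2U(y)$,*

$$h(M)\ge2\kappa\|M\|,\qquad\|M\|\ge\kappa\Big(|x-y|+\Big|\frac x{|x|}-\frac y{|y|}\Big|\Big).$$

The first inequality is due to Chu [Chu, Proposition 2.1]. We include a proof along the same lines.

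*Proof. The eigenvalues.* Since $U$ is invariant under orthogonal conjugation, we may compute the spectrum of $D^2U$ at

$$x=r\sqrt{2/3}\,\operatorname{diag}\big(\cos(t+2\pi k/3)\big)_{k=0,1,2},\qquad t=\tfrac\pi6-\tau,\quad|\tau|\le\tfrac\pi6 .$$

Put $a=1+r$ and $p=\cos3t=\sin3\tau$. Use (5) and $D^2P(x)[v,v]=6\sqrt6\operatorname{tr}(xv^2)$. The three off-diagonal directions are eigenvectors, with eigenvalues

$$m=-p+6a\sin\tau,\qquad -p\pm6a\cos(\tfrac\pi6\pm\tau).$$

On the diagonal plane $U=(r^2+r^3)\cos3t$. This gives the remaining eigenvalues $-\frac52p\pm R$, where

$$R^2=(6a-\tfrac32)^2p^2+(6a-3)^2(1-p^2).$$

The trace is $-8p$.

We use the inequality $|\sin s|\le\frac12|\sin3s|$ for $|s|\le\pi/6$. It gives $|m+\frac52p|\le(\frac32+3a)|p|\le R$. Also $|\sin\tau|\le\frac12\le\cos(\frac\pi6\pm\tau)$. So $m$ is the middle eigenvalue, and the two smallest eigenvalues sum to $-\sigma$, where

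$$\sigma=\tfrac72p+6a\cos(\tfrac\pi6-\tau)+R.$$

From $(6a-\frac32)|p|\le R\le6a-\frac32$ we get $\partial_aR\ge4$ and $\partial_pR\le3$. Hence, for $0\le\tau\le\pi/6$,

$$m_\tau\ge3a\cos\tau\,(1+4\sin^2\tau)\ge3a,\qquad\sigma_a\ge3\sqrt3+4\ge9,\qquad\sigma_\tau\le\tfrac{45}2a\cos3\tau.\tag{6}$$

*The first inequality.* Use primes for the quantities at $y$. Put $\ell=\max\{\lambda_{\max}(M),0\}$. Weyl's inequalities give

$$m-m'\le\ell,\qquad\sigma'-\sigma\le2\ell .$$

We claim that $d:=\tau-\tau'\le C\ell$. We may assume $d>0$.

If $\tau\ge0\ge\tau'$, then $m-m'\ge3d$ by (6), because $m$ is odd in $\tau$.

Otherwise we may assume $\tau>\tau'\ge0$, since replacing $(x,y)$ by $(-y,-x)$ does not change $M$. Then (6) gives

$$3ad\le\ell+6(a'-a)\sin\tau'.$$

This proves the claim if $a'\le a$. If $a'>a$, then (6) also gives

$$9(a'-a)\le2\ell+\tfrac{45}2ad\cos3\tau'.$$

Now $\sin\tau'\cos3\tau'\le\max_{s\ge0}s(1-4s^2)=1/(3\sqrt3)$. Therefore $3ad\le\frac53\ell+\frac5{\sqrt3}ad$. Since $5/\sqrt3<3$, the claim follows.

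Consequently $-\operatorname{tr}M=8(p-p')\le C\ell$. The nonnegative matrix $\ell I-M$ has trace at most $C\ell$, so $\|M\|\le C\ell$. Exchanging $x$ and $y$ completes the proof of the first inequality.

*The second inequality.* Let $\theta=x/|x|$, $\theta'=y/|y|$ and $z=\theta-\theta'$. Differentiating $|\nabla P|^2=9|x|^4$ gives

$$D^2P\,\nabla P=18|x|^2x,\qquad\operatorname{tr}\big(D^2P(x)D^2P(z)\big)=126\,x\cdot z.$$

By (5),

$$\operatorname{tr}\big(D^2U(x)D^2P(z)\big)=\big(126x+90\theta+6P(\theta)\nabla P(\theta)\big)\cdot z .$$

The Jacobian of $P\nabla P$ is $\nabla P\otimes\nabla P+PD^2P$, which is at least $-6I$ on $\overline B_1$. Also $(x-y)\cdot z\ge0$. Hence

$$\operatorname{tr}(MD^2P(z))\ge(90-36)|z|^2,$$

and so $|z|\le C\|M\|$. Finally, $6|x-y|=\|D^2P(x-y)\|\le\|M\|+C|z|$. ∎

We also need a standard extension device; compare [NTV, Chu]. Suppose that $\mathcal K\subset\mathcal S$ is nonempty and $h(X-Y)\ge\kappa\|X-Y\|$ for all $X,Y\in\mathcal K$. With $\lambda=1$ and $\Lambda=4/\kappa$, we have $\mathcal P^+(X-Y)\ge0$ for such $X,Y$. Therefore

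$$F_{\mathcal K}(M)=\inf_{Y\in\mathcal K}\mathcal P^+(M-Y)\tag{7}$$

vanishes on $\mathcal K$, is finite, and satisfies (1). It is an Isaacs operator with constant coefficients.

## 6. Proof of Theorem 4

Chu adds disjoint localized copies of $w$ to the background $P$. To make the singularities dense, we must insert new ones inside earlier copies, where the third derivatives may be far from those of $P$. A connectedness argument does this with no loss of ellipticity.

Put $h_\kappa(M)=h(M)-\kappa\|M\|$. This function is positively homogeneous and $2$-Lipschitz. Call $u\in C^{1,1}_{\rm loc}(\mathbb R^5)$ *admissible with margin $c>0$* if it is smooth off a finite set and, off that set,

$$h_\kappa\big(D^2u(x)-D^2u(y)\big)\ge c|x-y|.\tag{8}$$

The function $U$ is admissible by Lemma 7. So is $P$, since $h_\kappa(D^2P(z))=6(1-\kappa)|z|$. We use two facts.

**(A)** If $u$ has margin $c$, and $\phi$ is smooth with $\operatorname{Lip}(D^2\phi)\le c/4$, then $u+\phi$ has margin $c/2$.

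**(B)** If $u$ is admissible and smooth near $x_0$, then its homogeneous cubic Taylor term at $x_0$ is admissible. To see this, apply (8) at $x_0+sx$ and $x_0+sy$, divide by $s$, and let $s\to0^+$.

A *bubble* is a compactly supported function $v$ such that $v-aw\in C^\infty(\mathbb R^5)$ for some $a>0$. Its rescalings $v_\epsilon=\epsilon^3v(\cdot/\epsilon)$ are bubbles, and they tend to $0$ in $W^{2,\infty}$ as $\epsilon\to0$.

**Lemma 8.** *Let $u$ be admissible and smooth near $x_0$, with cubic Taylor term $Q$ there. Let $v$ be a bubble such that $Q+v$ is admissible. Then $u+v_\epsilon(\cdot-x_0)$ is admissible for all small $\epsilon$.*

*Proof.* Take $x_0=0$. Let $c$ be a margin for both $u$ and $Q+v$. By scaling, it is also a margin for $Q+v_\epsilon$. Choose $\rho$ so that $u$ is smooth in $B_\rho$ and $\operatorname{Lip}(D^2(u-Q))\le c/4$ there. Take $\epsilon$ so small that $\operatorname{supp}v_\epsilon\subset B_{\rho/2}$. We check (8) for $u+v_\epsilon$.

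- If $x,y\in B_\rho$, write $u+v_\epsilon=(Q+v_\epsilon)+(u-Q)$. Then (8) holds with $c/2$.
- If $x,y\notin B_{\rho/2}$, then (8) holds with $c$.
- Otherwise $|x-y|\ge\rho/2$. The left side of (8) is at least $c|x-y|-2\epsilon\|D^2v\|_\infty$, which exceeds $c|x-y|/2$ for small $\epsilon$. ∎

Let $\mathcal O$ be the set of admissible cubic forms. Call $Q\in\mathcal O$ *good* if $Q+v$ is admissible for some bubble $v$.

**Lemma 9.** *Every cubic in the connected component of $P$ in $\mathcal O$ is good.*

*Proof.* Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. The function $(1-\chi(\cdot/L))w$ is smooth, and its third derivatives are $O(1/L)$. Subtract it from $U$ and use (A). This shows that $P+\chi(\cdot/L)w$ is admissible for large $L$. So $P$ is good.

The set of good cubics is open, by (A).

It is also closed in $\mathcal O$. Let $Q\in\mathcal O$, and let $Q'$ be good, with bubble $v$. If $Q'$ is close enough to $Q$, then $Q+\chi\,(Q'-Q)$ is admissible by (A). Its cubic term at $0$ is $Q'$. By Lemma 8, $Q+\chi\,(Q'-Q)+v_\epsilon$ is admissible for small $\epsilon$. Since $\chi\,(Q'-Q)+v_\epsilon$ is a bubble, $Q$ is good. ∎

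Let $Z=\{x_1,x_2,\dots\}$ be a finite or countable dense subset of $K$, listed without repetition. Start with $u_0=P$. Suppose that $u_{k-1}$ is admissible, is smooth off $\{x_1,\dots,x_{k-1}\}$, and equals $P$ outside a compact set.

By (B), the cubic Taylor term of $u_{k-1}$ defines a continuous map

$$\mathbb R^5\setminus\{x_1,\dots,x_{k-1}\}\to\mathcal O.$$

The domain is connected, and the map equals $P$ far from the origin. By Lemma 9, its value at $x_k$ is good. Lemma 8 then gives a bubble $b_k$ with $\|b_k\|_{W^{2,\infty}}\le2^{-k}$ such that $u_k=u_{k-1}+b_k(\cdot-x_k)$ is admissible.

Put

$$u=P+\sum_kb_k(\cdot-x_k)\in C^{1,1}_{\rm loc}(\mathbb R^5).$$

The series of Hessians converges uniformly on $\mathbb R^5\setminus Z$ and represents $D^2u$. The margins may tend to zero, but $\kappa$ is fixed. Hence

$$h_\kappa\big(D^2u(x)-D^2u(y)\big)\ge0\qquad(x,y\notin Z).$$

Take $\mathcal K=D^2u(\mathbb R^5\setminus Z)$ in (7). By (T4), $F_{\mathcal K}(D^2u)=0$ in the viscosity sense.

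Uniform convergence gives $u\in C^2(\mathbb R^5\setminus K)$. It also shows that, for some $a_k>0$, the function $D^2u(x)-a_kD^2w(x-x_k)$ has a limit as $x\to x_k$ with $x\notin Z$.

Now $D^2w$ is nonconstant and homogeneous of degree zero. So the mean oscillation of $D^2u$ on $B_r(x_k)$ tends to a positive number as $r\to0$. Since $Z$ is dense in $K$, the theorem follows. ∎

## 7. Proof of Theorem 3

We approximate a smooth equation for $w$ by a piecewise affine one, and correct $w$ by a fixed point argument.

**Step 1: a smooth equation for $w$.** Let $H=D^2w|_{S^4}$ and $\mathcal K=H(S^4)$. Letting $|x|,|y|\to0$ in Lemma 7 gives

$$h\big(H(\theta)-H(\theta')\big)\ge2\kappa\|H(\theta)-H(\theta')\|\ge2\kappa^2|\theta-\theta'|.$$

So $H$ is a smooth embedding, and no tangent space of $\mathcal K$ contains a nonzero semidefinite matrix. By separation, each normal space (for the trace inner product) contains a positive definite matrix. A partition of unity gives a smooth positive definite normal field $A$ on $\mathcal K$.

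Let $\pi$ be the nearest point projection onto $\mathcal K$, and $d$ the distance to $\mathcal K$. Near $\mathcal K$, the function

$$G(M)=\operatorname{tr}\big(A(\pi M)(M-\pi M)\big)$$

is smooth. Its gradient equals $A$ on $\mathcal K$, and so is uniformly positive definite nearby. Both $G$ and $F_{\mathcal K}$ vanish on $\mathcal K$, so $|G-F_{\mathcal K}|\le Cd$.

Take a logarithmic cutoff $0\le\xi\le1$, equal to $1$ near $0$, with small support and with $\sup|s\xi'(s)|$ small. Put

$$F_1=\xi(d)G+(1-\xi(d))F_{\mathcal K}.$$

Almost everywhere, $DF_1$ is a convex combination of $DG$ and $DF_{\mathcal K}$, plus an error of size at most $Cd|\xi'(d)|$. So $F_1$ is uniformly elliptic.

Next take a smooth cutoff $\zeta$, equal to $1$ near $\mathcal K$ and supported in an open set where $F_1=G$. Put $F=\zeta F_1+(1-\zeta)\widetilde F_1$, where $\widetilde F_1$ is a sufficiently fine mollification of $F_1$. Then $F$ is smooth and uniformly elliptic, and $F\circ H=0$.

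**Step 2: the linearization.** Let $X$ be the space of functions homogeneous of degree two whose restriction to $S^4$ is $C^{2,\alpha}$. The operator

$$L\phi=\operatorname{tr}\big(DF(H)D^2\phi\big)\big|_{S^4}$$

is elliptic on $S^4$ with smooth coefficients. So $L:X\to C^\alpha(S^4)$ is Fredholm, and its range has a complement with a finite basis of smooth functions. Since $H$ is an embedding, we can write this basis as $\psi_1\circ H,\dots,\psi_m\circ H$ with $\psi_i\in C_c^\infty(\mathcal S)$.

For each $g\in C^\alpha(S^4)$ there is then a unique pair $(\phi_g,s_g)\in X\times\mathbb R^m$ with

$$L\phi_g+\sum_i(s_g)_i\,\psi_i\circ H=g,\qquad\phi_g\perp\ker L\ \text{ in }L^2(S^4).$$

It satisfies $\|\phi_g\|_X+|s_g|\le C\|g\|_{C^\alpha}$.

Put $F_s=F+\sum_is_i\psi_i$ and $\mathcal B=\{g:\|g\|_{C^\alpha}\le\rho\}$. For small $\rho$, Taylor's formula gives

$$\|F_{s_g}(H+D^2\phi_g)-g\|_{C^\alpha(S^4)}\le C\rho^2\qquad(g\in\mathcal B).\tag{9}$$

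**Step 3: a piecewise affine equation.** Fix a closed cube $\mathcal Q\subset\mathcal S$ containing $\mathcal K$ in its interior. Let $F_s^j$ be the piecewise affine interpolant of $F_s$ on the standard triangulation of $\mathcal Q$ with $j$ subdivisions per side. It depends affinely on $s$, and

$$\|F_s^j-F_s\|_{W^{1,\infty}(\mathcal Q)}\le C/j\qquad(|s|\le1).$$

For small $\rho$ and $g\in\mathcal B$, the function $H+D^2\phi_g$ takes values in $\mathcal Q$. Define

$$\Phi(g)=g-F^j_{s_g}(H+D^2\phi_g).$$

Composing a $C^\alpha$ map with a Lipschitz function multiplies its seminorm by at most the Lipschitz constant. With (9), this gives

$$\|\Phi(g)\|_{C^\alpha}\le C\rho^2+C/j.$$

So $\Phi(\mathcal B)\subset\mathcal B$ if $\rho$ is small and then $j$ is large.

The set $\mathcal B$ is convex and compact in $C^0(S^4)$. Suppose $g_k\to g$ uniformly in $\mathcal B$. By compactness and the uniqueness in Step 2, $(\phi_{g_k},s_{g_k})\to(\phi_g,s_g)$ in $C^2(S^4)\times\mathbb R^m$. Thus $\Phi$ is continuous in the $C^0$ topology.

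Schauder's theorem gives a fixed point $g$. With $s=s_g$ and $\tilde w=w+\phi_g$, homogeneity yields

$$F_s^j(D^2\tilde w)=0\quad\text{in }\mathbb R^5\setminus\{0\}.$$

For small $\rho$, the Hessian $D^2\tilde w$ is nonconstant. It is homogeneous of degree zero, so $\tilde w$ is $C^{1,1}$ but not $C^2$.

The gradient of each affine piece of $F_s^j$ is within $C(\rho+1/j)$ of a value of $DF$, and so is positive definite. A continuous piecewise affine function on a convex polytope is a finite minimum of finite maxima of its affine pieces [O]. Repeating entries if necessary, we obtain

$$F_s^j(M)=\min_\gamma\max_\beta\,[\operatorname{tr}(A_{\beta\gamma}M)-c_{\beta\gamma}]\qquad(M\in\mathcal Q).$$

The right side is a finite uniformly elliptic Isaacs operator on all of $\mathcal S$. By (T4), $\tilde w$ is a viscosity solution of the corresponding equation. This proves (a).

**Step 4: proof of (b).** With $\chi$ as in Lemma 9, put $V=\chi\tilde w$ and

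$$g_0=\min_\gamma\max_\beta\,[\operatorname{tr}(A_{\beta\gamma}D^2V)-\chi c_{\beta\gamma}],\qquad g_{\beta\gamma}=\chi c_{\beta\gamma}+g_0 .$$

The function $g_0$ vanishes on $B_{1/2}\setminus\{0\}$. So $g_{\beta\gamma}\in C_c^\alpha(B_1)$, and $V$ solves (3) almost everywhere with costs $g_{\beta\gamma}$.

As in [Chu], choose distinct points $x_k\notin K$ whose set of accumulation points is $K$. This is possible because $K$ is compact and nowhere dense. Choose $r_k\le2^{-k}$ so that the balls $B_{r_k}(x_k)$ are disjoint. Set

$$u=\sum_kr_k^3\,V\Big(\frac{\cdot-x_k}{r_k}\Big),\qquad f_{\beta\gamma}=\sum_kr_k\,g_{\beta\gamma}\Big(\frac{\cdot-x_k}{r_k}\Big).$$

These series converge in $W^{2,\infty}$ and in $C^\alpha$, respectively. Equation (3) holds almost everywhere, and hence in the viscosity sense by (T4). The closed set $\operatorname{Sing}(u)$ contains every $x_k$, so it contains $K$. ∎

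## 8. Removing the running costs

Suppose that a $C^{1,1}$ function $u$ of five variables solves (3) with constant coefficients and bounded costs $f_{\beta\gamma}$. This is the case in Theorem 3(a). It is also the case in Theorem 4 on a ball $B$, if we take $\mathcal K=D^2u(B\setminus Z)$ in (7).

Choose $b$ so large that $b\operatorname{tr}A_{\beta\gamma}-f_{\beta\gamma}\ge1$ for all $\beta,\gamma$. Put

$$\hat u(x,t)=u(x)+\tfrac12\big(t^2-b|x|^2\big),\qquad\hat A_{\beta\gamma}=\operatorname{diag}\big(A_{\beta\gamma},\ b\operatorname{tr}A_{\beta\gamma}-f_{\beta\gamma}\big).$$

Then $\operatorname{tr}(\hat A_{\beta\gamma}D^2\hat u)=\operatorname{tr}(A_{\beta\gamma}D^2u)-f_{\beta\gamma}$ almost everywhere. So $\hat u$ solves the uniformly elliptic equation

$$\inf_\gamma\sup_\beta\operatorname{tr}(\hat A_{\beta\gamma}D^2\hat u)=0$$

in six variables, and $\operatorname{Sing}(\hat u)=\operatorname{Sing}(u)\times\mathbb R$.
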